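\documentclass[11pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathrm H}
\newcommand{\one}{\mathbf 1}

\title{On the distance between the primes and sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\PP$ be the set of primes. We prove that
$$
\bigl((A+B)\bigtriangleup\PP\bigr)(x)\gg \frac{x^{2/3}}{(\log x)^7}
$$
for all $A,B\subseteq\mathbb N$ with $|A|,|B|\ge2$, which is a quantitative form of Ostmann's conjecture. For sums of $k\ge3$ sets, we raise Leonetti's exponent $1-1/k$ to $1-2k/(2k^2+k+1)$. The first proof adapts the method of OpenAI to finite sets at a single scale, with some composite sums allowed. The second combines a sieve estimate with entropy inequalities.
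\end{abstract}

\maketitle

\section{Introduction and Main Results}

For a subset $S$ of the nonnegative integers $\mathbb N$, put $S(x):=|S\cap[0,x]|$. We call a sumset \emph{nontrivial} if every summand is a subset of $\mathbb N$ with at least two elements. Ostmann's inverse Goldbach conjecture asserts that $(A+B)\bigtriangleup\PP$ is infinite for every nontrivial sumset $A+B$.

Elsholtz \cite{El} proved the analogue for three summands; see also Shao \cite{Sh}. Elsholtz and Harper \cite{EH} located the counting functions of a hypothetical binary counterexample near $\sqrt x$, and Leonetti \cite[Theorem 1.1]{Le} sharpened their bounds to $\sqrt x/\log x\ll A(x),B(x)\ll\sqrt x$. A recent preprint of OpenAI \cite{OA} presents a proof of the conjecture. Its conclusion is qualitative, and it uses both that all large primes are sums and that all large sums are prime.

For $k\ge3$ summands, Leonetti \cite[Theorem 1.3]{Le} obtained the quantitative estimate
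\begin{equation}\label{eq:Le}
\bigl((A_1+\cdots+A_k)\bigtriangleup\PP\bigr)(x)\gg (x/\log x)^{1-1/k}.
\end{equation}
We know of no earlier bound of this kind for two summands. Our main result provides one, and its exponent exceeds the value $1/2$ suggested by \eqref{eq:Le}.

\begin{thm}\label{thm:two}
Every nontrivial sumset $A+B$ satisfies
$$
\bigl((A+B)\bigtriangleup\PP\bigr)(x)\gg\frac{x^{2/3}}{(\log x)^7}\quad\text{as }x\to\infty.
$$
\end{thm}

In particular, the prime powers are not asymptotically a nontrivial sumset. For three summands this is \cite[Corollary 1.4]{Le}.

\begin{cor}\label{cor:powers}
Theorem \ref{thm:two} remains true if $\PP$ is replaced by the set of prime powers.
\end{cor}

Our second result improves the exponent in \eqref{eq:Le} for every $k$. For $k=3$ it gives $8/11$ in place of $2/3$.

\begin{thm}\label{thm:many}
Fix $k\ge3$ and put $\theta_k:=1-\frac{2k}{2k^2+k+1}$. Every nontrivial sumset $A_1+\cdots+A_k$ satisfies
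$$
\bigl((A_1+\cdots+A_k)\bigtriangleup\PP\bigr)(x)\ge x^{\theta_k-o(1)}\quad\text{as }x\to\infty.
$$
\end{thm}

Theorem \ref{thm:two} is deduced from a statement about finite sets, in which $A+B$ need not cover the primes.

\begin{thm}\label{thm:finite}
Fix $c,K>0$ and let $N$ be sufficiently large. If $A,B\subseteq\{0,\ldots,N\}$ satisfy
$$
|A|,|B|\ge N^c\quad\text{and}\quad |A||B|\ge N/(\log N)^K,
$$
then $a+b\notin\PP$ for at least $|A||B|/(\log N)^5$ pairs $(a,b)\in A\times B$.
\end{thm}

The proof of Theorem \ref{thm:finite} quotes no result of \cite{OA}, but its design comes from that paper. This includes the positive statistic, the iterated Cauchy--Schwarz transfers with their auxiliary primes, and the averaging over permutations of ``bulk'' primes. Section \ref{sec:centre} follows \cite[Section 3]{OA} closely. We make two main changes. The appeal to prime coverage is replaced by Lemma \ref{lem:sharp}, a differenced larger sieve in the spirit of Green and Harper \cite{GH}, together with an equidistribution estimate of the type studied by Kowalski and Soundararajan \cite{KS}. Also, we freeze a new family of primes at every transfer. This variant of the anchors of \cite{OA} makes it unnecessary to treat characters of higher order separately.

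We do not reach the expected order of magnitude $x/\log x$. In particular, we do not settle the conjecture of Hu and Yip \cite[Section 9]{HY}, which would imply that no $o(x/\log x)$ perturbation of $\PP$ is a nontrivial sumset. We obtain the exponent $1-o(1)$ only when sums have few representations, see Remark \ref{rmk:few}.

\subsection*{Notation}
Throughout, $N$ is large, $L:=\log N$ and $e(t):=\exp(2\pi it)$. Norms, inner products and Fourier coefficients of periodic functions refer to the uniform probability measure, and $\|\cdot\|:=\|\cdot\|_2$. For odd $q$, we write $\chi_q$ for the Jacobi symbol $(\frac\cdot q)$. We fix an even Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[0,1]$ and $\widehat\phi$ supported in $[-1,1]$. By Poisson summation,
\begin{equation}\label{eq:mean}
\sum_{x\in\mathbb Z}\phi(x/N)f(x)=N\widehat\phi(0)\,\E f\quad\text{if $f$ has period at most $N$.}
\end{equation}

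\section{Proof of Theorem \ref{thm:two} and Corollary \ref{cor:powers}}

In this section we assume Theorem \ref{thm:finite}. Two further facts are needed.

\begin{lem}[{\cite[Lemma 3.3]{Le}}]\label{lem:Le}
Let $A+B$ be nontrivial and $m(x):=((A+B)\bigtriangleup\PP)(x)$. For all large $x$ with $m(x)\le x/(\log x)^8$, we have $A(x/4),B(x/4)\ll x^{3/5}+m(x)$.
\end{lem}

\begin{lem}\label{lem:reg}
Let $\pi_1,\ldots,\pi_m$ be maps on a set $G$ with $1\le|G|\le N$. There are $G'\subseteq G$ with $|G'|\ge|G|/(2L)^m$ and numbers $n_i$ such that $\pi_i$ takes at most $n_i$ values on $G'$, each at most $2|G|/n_i$ times.
\end{lem}

\begin{proof}
Classify each element by the dyadic ranges $[d_i,2d_i)$ containing the sizes of its fibres. Take the largest class, and put $n_i:=|G|/d_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Put $N:=\lfloor x/4\rfloor$ and $E:=((A+B)\setminus\PP)\cap[0,x]$. We may assume $m(x)\le x^{2/3}$. Choose one representation $(a,b)$ of each prime $p\le N$ in $A+B$, and apply Lemma \ref{lem:reg} to the two coordinates. We obtain a set $G'$ of $\gg N/L^3$ pairs with distinct sums. If $A_1,B_1$ are its projections, then each $a\in A_1$ lies in at most $8L^2|G'|/|A_1|$ pairs, and similarly for $B_1$.

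We have $|A_1||B_1|\gg N/L^3$, so Lemma \ref{lem:Le} gives $|A_1|,|B_1|\gg N^{1/3}/L^3$. Hence Theorem \ref{thm:finite} applies to any two subsets of $A_1$ and $B_1$ of relative density at least $L^{-5}$. Define
$$
B_a:=\{b'\in B_1:a+b'\in E\},\qquad A_b:=\{a'\in A_1:a'+b\in E\}.
$$
By that theorem, fewer than $|A_1|/L^5$ elements $a\in A_1$ have $|B_a|<|B_1|/L^5$, and symmetrically. So at least half of the pairs $(a,b)\in G'$ satisfy both $|B_a|\ge|B_1|/L^5$ and $|A_b|\ge|A_1|/L^5$. For each of them, the theorem supplies at least $|A_1||B_1|/L^{15}$ pairs $(a',b')\in A_b\times B_a$ with $a'+b'\in E$.

We now count paths of length three, as in \cite{SSV}. Since $a+b=(a+b')-(a'+b')+(a'+b)$, these three elements of $E$ determine $(a,b)\in G'$, and then $a'$ and $b'$. Therefore
$$
m(x)^3\ge|E|^3\gg|G'||A_1||B_1|/L^{15}\gg N^2/L^{21}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
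Only $O(\sqrt x)$ prime powers up to $x$ are not prime.
\end{proof}

\begin{rmk}\label{rmk:few}
If each $n$ has $n^{o(1)}$ representations in $A+B$, then $m(x)=x^{1-o(1)}$. Indeed, if $m(x)\le x^{1-c}$, then Lemma \ref{lem:Le} shows that Theorem \ref{thm:finite} applies to $A\cap[0,N]$ and $B\cap[0,N]$, and $\gg N/L^6$ pairs have their sum in $E$.
\end{rmk}

\section{Proof of Theorem \ref{thm:many}}

This section is independent of Theorem \ref{thm:finite}. Its sieve input is the following.

\begin{lem}\label{lem:sieve}
Fix $c>0$. Let $u$ be a random integer in $[0,N]$ which takes each value with probability at most $N^{-c}$. Then $\Pr(u+v\notin\PP)\ge L^{-2}$ for all but $\sqrt N L^{O_c(1)}$ integers $v\in[0,N]$.
\end{lem}

\begin{proof}
Fix an integer $i\ge1/c$ and put $Z:=N^{1/(2i)}/2$. For primes $Z<p\le2Z$, let $\nu_p(x):=p\Pr(p\mid x+u)$. If $u'$ is an independent copy of $u$, then
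$$
\sum_p\|\nu_p\|^2/p=\sum_p\Pr(p\mid u-u')\ll1.
$$
So $\|\nu_p\|^2\ll L$ on a set $\mathcal P$ of $\gg Z/L$ primes. For these, $f_p:=1-\nu_p$ has mean zero and $\E|f_p|^m\ll_m (ZL)^{m/2}/Z$ for $m\ge2$. Expanding and using \eqref{eq:mean}, we get
$$
\sum_x\phi(x/N)\Bigl(\sum_{p\in\mathcal P}f_p(x)\Bigr)^{2i}\ll N(ZL)^i.
$$
If $v>2Z$ is exceptional, then $\sum_p\nu_p(v)\ll Z/L^2$, so $\sum_{p\in\mathcal P}f_p(v)\gg Z/L$. Thus there are $\ll Z+NL^{3i}/Z^i$ exceptions.
\end{proof}

Let $\HH$ denote Shannon entropy divided by $\log N$. For finitely valued integer random variables $X,Y,Z$, each of $(X+Z,Y)$ and $(Y+Z,X)$ determines $X+Y+Z$. Submodularity therefore gives
\begin{equation}\label{eq:sub}
\HH(X+Y+Z)+\HH(X,Y,Z)\le\HH(X+Z)+\HH(Y+Z)+\HH(X)+\HH(Y).
\end{equation}
For independent variables this is the inequality of Kaimanovich and Vershik \cite{KV}.

\begin{proof}[Proof of Theorem \ref{thm:many}]
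Fix $0<\kappa<1/k$, and suppose that the symmetric difference has at most $x^{1-\kappa}$ elements up to $x$ for arbitrarily large $x$. We must show that $\kappa\le1-\theta_k$. We omit terms $o(1)$ from relations between entropies and exponents.

Put $N:=\lfloor x/4\rfloor$ and let $E$ be the set of nonprime elements of the sumset up to $x$. Take the lexicographically least representation $(a_1,\ldots,a_k)$ of each prime $s\le N$ in the sumset. By minimality, $s-a_j$ determines $(a_i)_{i\ne j}$. Apply Lemma \ref{lem:reg} to the $2k$ maps $a_j$ and $s-a_j$, and choose a tuple uniformly from the resulting set $G'$, which has size $N^{1-o(1)}$. Write
$$
\gamma_j:=\HH(a_j),\qquad\beta_j:=1-\HH(s-a_j)=\HH(a_j\mid(a_i)_{i\ne j}).
$$
If one of these $2k$ variables has entropy $h$, then it takes at most $N^{h+o(1)}$ values, each with probability at most $N^{-h+o(1)}$. Its entropy is thus unchanged by conditioning on an event of probability $N^{-o(1)}$.

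Lemma \ref{lem:Le} gives $\beta_j\ge\kappa$, and the chain rule gives $\gamma_j+\sum_{i\ne j}\beta_i\le1$. Choose $j$ with $\beta:=\beta_j$ minimal, and put $\gamma:=\gamma_j$, $c:=a_j$, $y:=s-a_j$. Then
\begin{equation}\label{eq:beta}
\kappa\le\beta\le\gamma\le1-(k-1)\beta.
\end{equation}
In particular, $\HH(y)=1-\beta\ge2/3$.

Let $T:=2k+1$ and take independent copies $(y_t,c_t)$, $1\le t\le T$. We claim that
\begin{equation}\label{eq:half}
y_t+c_i\in E\quad\text{for all }i<t
\end{equation}
with probability $N^{-o(1)}$. Reveal the pairs in decreasing order, and let $C_t$ be the set of values of $c$ with $y_i+c\in E$ for all $i>t$. Suppose that $\Pr(c\in C_t)\ge L^{-2(T-t)}$. By Lemma \ref{lem:sieve}, applied to $c$ conditioned on $C_t$, the corresponding bound holds for $C_{t-1}$ unless $y_t$ lies in a set of size $N^{1/2+o(1)}$. This has probability at most $N^{-1/6+o(1)}$. Hence, with probability at least $L^{-2T}/2$, we have $c_t\in C_t$ and the process continues. The claim follows.

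Now condition on \eqref{eq:half}. The $T$ pairs have joint entropy $T$, so functions of disjoint sets of pairs have mutual information $o(1)$. Put $Z_t:=c_1+\cdots+c_t$. For $i<t$ we have $\HH(y_t+c_i)\le1-\kappa$. Applying \eqref{eq:sub} to $(Z_{i-1},c_i,y_t)$ for $i=1,\ldots,t-1$, we obtain
$$
\HH(y_t+Z_{t-1})\le1-\beta+(t-1)(\beta-\kappa).
$$
Next, apply \eqref{eq:sub} to $(y_t,c_t,Z_{t-1})$. Its left side is at least $2+\HH(Z_{t-1})$, so
$$
\HH(Z_t)-\HH(Z_{t-1})\ge2\beta-\gamma-(t-1)(\beta-\kappa).
$$
Sum this over $2\le t\le T$. Since $\HH(Z_1)=\gamma$ and $0\le Z_T\le TN$, we get from \eqref{eq:beta} that
$$
1\ge4k\beta-(2k-1)\gamma-k(2k+1)(\beta-\kappa)\ge\beta+k(2k+1)\kappa-(2k-1).
$$
As $\beta\ge\kappa$, this yields $(2k^2+k+1)\kappa\le2k$.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}

Suppose that there are counterexamples with $N$ arbitrarily large. We show that $A$ correlates with translated quadratic characters, and then that many of its elements are values of one quadratic polynomial. This will contradict the Siegel--Walfisz theorem.

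\subsection{Test functions}

Call $a\in A$ and $b\in B$ \emph{partners} if $a+b\notin\PP$. All but $|A|/L$ elements of $A$ have at most $|B|/L^4$ partners, and symmetrically. Lemma \ref{lem:sieve} gives $|A|,|B|\le\sqrt NL^{O_c(1)}$, so both sizes are within a power of $L$ of $\sqrt N$. We increase $K\ge1$, and delete the exceptional and the small elements. We may then assume that
$$
|A|,|B|\ge X:=\sqrt N/L^K,\qquad A,B\subseteq(X,N],
$$
and that the partners of any element form a proportion at most $2L^{-4}$ of the other set.

For a finite set $V\subseteq\mathbb Z$, let $\mu_{V,p}(x):=p\Pr_{v\in V}(v\equiv x\bmod p)$. Put $\mu_p:=\mu_{A,p}$ and $\nu_p:=\mu_{-B,p}$. For all $a\in A$ and $b\in B$,
\begin{equation}\label{eq:orth}
\sum_{p\le X}\frac{\log p}p\,\nu_p(a)\ll L^{-3},\qquad\sum_{p\le X}\frac{\log p}p\,\mu_p(-b)\ll L^{-3}.
\end{equation}
Counting congruent pairs as in the larger sieve, we have
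\begin{equation}\label{eq:larger}
\sum_{p\le|V|}\frac{\log p}p\|\mu_{V,p}\|^2\le L+O(1)\quad\text{for }V\subseteq[-N,N].
\end{equation}
Moreover, real functions $\mu,\nu$ of mean one satisfy
\begin{equation}\label{eq:id}
\|\mu+\nu-2\|^2=\|\mu\|^2+\|\nu\|^2+2\langle\mu,\nu\rangle-4.
\end{equation}
Hence $\sum_{p\le X}\frac{\log p}p\|\mu_p+\nu_p-2\|^2\ll K\log L$.

Call a prime $p\le X$ \emph{good} if $\|\mu_p\|^2+\|\nu_p\|^2\le5$. The sum of $(\log p)/p$ over the other primes $p\le X$ is $O(K\log L)$. A \emph{good scale} is a power of two $Z$ such that at least $9/10$ of the primes in $(Z,2Z]$ are good. Every $Z\in[L,N^{1/3}]$ is followed by a good scale within a factor $L^{O(K)}$. A \emph{block} at scale $Z$ is a set of at least $Z/L^2$ good primes in $(Z,2Z]$, with the uniform distribution.

For good $p$, the set $T_p:=\{x\bmod p:\nu_p(x)\ge1/2\}$ has density $\tau_p\ge c_0:=1/20$, by Cauchy--Schwarz. Put
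$$
f_p:=c_0(1-\one_{T_p}/\tau_p).
$$
Then $\E f_p=0$, $|f_p|\le1$, and $f_p=c_0$ outside $T_p$. By \eqref{eq:orth},
\begin{equation}\label{eq:T}
\sum_{p:\ a\in T_p}\frac{\log p}p\ll L^{-3}\quad\text{for every }a\in A.
\end{equation}
In particular, $\E_{p\in\mathcal P}f_p(a)=c_0+O(1/L)$ for every block $\mathcal P$ and every $a\in A$.

\begin{lem}\label{lem:sharp}
There is an absolute constant $\eta>0$ with the following property. Let $f_p^\sharp$ be the part of the Fourier expansion of $f_p$ whose coefficients have modulus greater than $N^{-\eta}$. If $\mathcal P$ is a block at a scale $N^{1/4+o(1)}$, then $\E_{a\in A}|\E_{p\in\mathcal P}f^\sharp_p(a)|^2=o(1)$.
\end{lem}

\begin{proof}
Put $A_h:=A\cap(A-h)$. We first show that $\sum_h|A_h|^2\le N^{3/2-10\eta}$. Suppose not, and put $X':=N^{1/2-11\eta}$. Then $R:=\{h:|A_h|\ge X'\}$ has at least $X'$ elements. Choose $p\le X'$ with probability proportional to $(\log p)/p$. By \eqref{eq:larger}, $\E_p\|\mu_{V,p}\|^2\le2+O(\eta)$ for $V=-B$, $V=R$, and $V=A_h$ with $h\in R$. By \eqref{eq:orth} and \eqref{eq:id}, both $\nu_p$ and $\nu_p(\cdot+h)$ are at mean square distance $O(\eta)$ from $2-\mu_{A_h,p}$. Therefore
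$$
\E_p\sum_{r\ne0}|\widehat\nu_p(r)|^2\,\E_{h\in R}|1-e(rh/p)|^2=\E_p\E_{h\in R}\|\nu_p-\nu_p(\cdot+h)\|^2\ll\eta.
$$
With probability at least $1/3$, the prime $p$ is large and good, $\langle\mu_p,\nu_p\rangle\le1/2$, and $\|\mu_{R,p}\|^2\le5$. In that case $\|\nu_p-1\|\ge1/4$, and any set of at most $p/20$ classes contains at most half of $R$. The left side is thus $\gg1$, a contradiction for small $\eta$.

The large sieve, applied to $\one_A*\one_A$, now gives
$$
\sum_{\substack{p,q\in\mathcal P\\p\ne q}}\ \sum_{\substack{r\bmod pq\\(r,pq)=1}}\bigl|\E_{a\in A}e(ra/pq)\bigr|^4\le N^{1/2-10\eta+o(1)}.
$$
The coefficients of $f_p^\sharp$ have absolute sum at most $N^\eta$. Expanding the square and using H\"older's inequality, we bound the quantity in the statement by $N^{2\eta}(|\mathcal P|^{-1}+N^{-5\eta/2+o(1)})$.
\end{proof}

The \emph{transform} of a function $f$ modulo $M$ is the function $g$ such that $f(x)=M^{-1/2}\sum_{a\bmod M}g(a)e(ax/M)$. We have $\|g\|=\|f\|$ and
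\begin{equation}\label{eq:poisson}
\sum_x\phi(x/N)f(x)=\sqrt N\sum_{s\in\mathbb Z}g(s)\sqrt{N/M}\,\widehat\phi(sN/M).
\end{equation}
Given real functions of mean zero modulo primes, let $g_m$ be the transform of their product over $p\mid m$. We agree that $g_m(a/b)=0$ unless $m$ is squarefree and $(ab,m)=1$. Then
\begin{equation}\label{eq:twist}
g_{mm'}(x)=g_m(x/m')\,g_{m'}(x/m),\qquad g_m(-x)=\overline{g_m(x)}.
\end{equation}

\subsection{Correlation with quadratic characters}\label{sec:transfer}

Put $k:=2\lceil L^{1/3}\rceil$ and $\varepsilon:=\exp(-(\log L)^2)$. Fix a good scale $Y$ with $N\le Y^{k-1}\le NL^{O(Kk)}$, so that $\log Y\asymp L^{2/3}$.

For a good prime $\ell\in(Y,2Y]$, let $a_t:=\langle f_\ell,\chi_\ell(\cdot-t)\rangle$. Since $\langle\chi_\ell(\cdot-t),\chi_\ell(\cdot-t')\rangle=\one_{t=t'}-1/\ell$, we have $f_\ell=\sum_ta_t\chi_\ell(\cdot-t)$ and $\sum_ta_t^2\le1$. Let $f_\ell^{\rm q}$ be the part of this sum with $|a_t|>\varepsilon$. Its coefficients have absolute sum at most $1/\varepsilon$. Hence $\tilde f_\ell:=f_\ell-f_\ell^{\rm q}$ satisfies
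\begin{equation}\label{eq:unif}
\|\tilde f_\ell\|\le1,\qquad|\tilde f_\ell|\le2/\varepsilon,\qquad|\langle\tilde f_\ell,\chi_\ell(\cdot-t)\rangle|\le2\varepsilon\quad\text{for all }t.
\end{equation}

Put $I:=(\exp L^{0.8},\exp L^{0.9}]$. The next lemma is a special case of Gallagher's prime number theorem (\cite[Theorem 7]{Ga}, or \cite[Lemma 4.3]{MV}). The lower bound for $q_0$ is Siegel's theorem.

\begin{lem}\label{lem:pnt}
There is at most one exceptional modulus $q_0\le\exp L^{0.7}$, larger than any fixed power of $L$, such that the following holds. Let $q\le\exp L^{0.7}$ not be a multiple of $q_0$, and let $(x,(1+\delta)x]\subseteq I$ with $\delta\asymp\exp(-L^{0.1})$. Then each reduced class modulo $q$ receives a share $(1+O(\exp(-L^{0.09})))/\varphi(q)$ of the sum of $1/p$ over this interval.
\end{lem}

\begin{prop}\label{prop:quad}
There is a block $\mathcal L$ at scale $Y$ such that $\E_{\ell\in\mathcal L}f_\ell^{\rm q}(a)\ge c_0/4$ for $\gg_K|A|$ elements $a\in A$.
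\end{prop}

\begin{proof}
\emph{Parameters.} Fix a large integer $J\ge K$, and put
$$
n:=2\lceil J\log L\rceil,\qquad\Gamma:=J^n=L^{O_J(1)}.
$$
Implied constants without a subscript are absolute. Thus any factor $L^{O(J)}e^{O(n)}$ is at most $\Gamma^{1/10}$. Fix a Lipschitz function $\psi:\mathbb R\to[0,1]$ which equals $1$ on $[1,4]$ and is supported in $[1/2,5]$.

A \emph{bulk prime} is a good prime $p\in I$, chosen with probability $1/(\mathcal Hp)$, where $\mathcal H\sim\frac1{10}\log L$. Four independent bulk primes all exceed $\exp(L^{0.9}/2)$ with probability $\gg(\log L)^{-4}$. By pigeonholing, there is $\Delta\ge\exp(2L^{0.9})$ with $\E\,\psi(p_1\cdots p_{n/2}/\Delta)\ge1/L$. Choose good scales $U_J,\ldots,U_1,Z$, in this order, such that
$$
U_t^2\,\Gamma^{25}\approx\Delta^2\prod_{i>t}(U_iY)^2,\qquad Z^4\Delta^2\prod_{t\le J}(U_tY)^2\approx N\Gamma^7,
$$
where $\approx$ allows a factor $\Gamma^{1/10}$. Then $\exp L^{0.9}<U_t\le N^{o(1)}$ and $Z=N^{1/4-o(1)}$. Choose pairwise disjoint blocks $\mathcal U_t$ at scale $U_t$ and $\mathcal L_t$ at scale $Y$, for $1\le t\le J$, and $\mathcal Q_1,\mathcal Q_2$ at scale $Z$. We require that no prime of $\mathcal L_t$ divides $q_0$.

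Let $\tilde f_p$ be as in \eqref{eq:unif} on the blocks $\mathcal L_t$. Let $\tilde f_p:=f_p-f_p^\sharp$ on $\mathcal Q_1\cup\mathcal Q_2$, and $\tilde f_p:=f_p$ elsewhere. Let $g_m$ denote the associated transforms.

Suppose that, for each $\mathcal L_t$, the inequality in the proposition holds for fewer than $|A|/(2J)$ elements. By Lemma \ref{lem:sharp}, all $2J+2$ block averages of $\tilde f_p(a)$ are then at least $c_0/2$ on a third of $A$. We shall derive a contradiction.

\emph{The weights.} Put $G:=Z^2$. A \emph{giant} is a random product $q_1q_2$ with $q_i\in\mathcal Q_i$. It lies in $(G,4G]$ and takes each value with probability at most $L^4/G$.

For $0\le j\le J$, put $r:=2^j$. A \emph{list of level $j$} has $r$ rows. Each row consists of $n$ bulk primes and two primes from each of $\mathcal U_t,\mathcal L_t$ with $t>j$, all chosen independently. Lists are written in bold, and the corresponding plain letter is the product of the entries. We split a list of level $j$ as $\mathbf v=(\mathbf u,\mathbf z,\mathbf y)$, where $\mathbf u$ and $\mathbf z$ contain the entries from $\mathcal U_{j+1}$ and $\mathcal L_{j+1}$. These two are empty if $j=J$. For $j<J$, two copies $\mathbf y,\mathbf y'$ form a list of level $j+1$. The primes of $\mathbf z$ will be frozen at this step, and we set $D_0:=1$, $D_{j+1}:=D_jz$.

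We define weights $w_j(s;P,Q,\mathbf v)$, depending also on $D_j$, for all integers $s$ and all integers $P,Q\in[G/2,5G]$. They vanish unless $s\ne0$ and $(s,PQ)=1$. Subject to this rule,
$$
w_0(s;P,Q,\mathbf v):=\psi(d'/\Delta)\psi(d''/\Delta)\sqrt{N/M}\,\widehat\phi(sN/M),\qquad M:=PQv,
$$
where $d',d''$ are the products of the two halves of the bulk primes. Next, put
$$
\tilde w_j(h;P,Q,\mathbf v):=g_z\Bigl(\frac h{D_jPuQy}\Bigr)w_j(h;P,Q,\mathbf v),
$$
and define $w_{j+1}(s;Q,Q',(\mathbf y,\mathbf y'))$ to be
\begin{equation}\label{eq:rec}
\E_{\mathbf u}\one_{u\text{ squarefree}}\,u\!\!\sum_{\substack{h,h',P\\sPu=hQ'y'-h'Qy}}\!\!\psi(P/G)\,\tilde w_j(h;P,Q,\mathbf u,\mathbf z,\mathbf y)\,\overline{\tilde w_j(h';P,Q',\mathbf u,\mathbf z,\mathbf y')}.
\end{equation}
On the support of $w_0$ we have $\Gamma^6\le M/N\le\Gamma^8$ and $|s|\le\Gamma^8$. By the choice of scales and induction, on the support of $w_j$ we have
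\begin{equation}\label{eq:size}
\Gamma^{24r}\le\frac{Qy}{Pu}\le\Gamma^{26r}\quad(j<J),\qquad|s|\le\Gamma^{35r}.
\end{equation}
In particular, these frequencies $s$ are smaller than all the bulk and block primes.

Let $W_j$ be the average of $w_j$ over all permutations of the $rn$ bulk primes. Define
\begin{align*}
S_j&:=\E\sum_sg_{PQv}(s/D_j)\,w_j(s;P,Q,\mathbf v),\\
\mathcal E_j&:=\frac1G\sum_{P\in\mathbb Z}\psi(P/G)\,\E\sum_s\Bigl|g_{Qzy}\Bigl(\frac s{D_jPu}\Bigr)\Bigr|^2|W_j(s;P,Q,\mathbf v)|^2.
\end{align*}
The expectations are over $D_j$, $\mathbf v$ and a giant $Q$, and in $S_j$ also over a giant $P$. Section \ref{sec:energy} proves that
\begin{equation}\label{eq:energy}
\mathcal E_j\le\Gamma^{17r}r^{-rn}\qquad(0\le j\le J).
\end{equation}

\emph{The initial bound.} Let $F(x)$ be the product of the $2J+2$ block averages of $\tilde f_p(x)$ and of
$$
\E\,\psi(p_1\cdots p_{n/2}/\Delta)f_{p_1}(x)\cdots f_{p_{n/2}}(x).
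$$
By \eqref{eq:T}, this last factor is at least $c_0^{n/2}(1/L-O(n/L^3))$ on $A$. Hence
$$
\sum_x\phi(x/N)F(x)^2\ge\sqrt N\,\Gamma^{-1/10}.
$$
Expand the square. By \eqref{eq:poisson}, the tuples of distinct primes contribute $\sqrt NS_0$. Any other tuple gives a function of period at most $M/Y<N$. Its mean is zero unless every prime is repeated, and then has modulus at most $1$.

In the latter case $M\ge\sqrt M\operatorname{rad}(M)$. A given tuple has probability at most $L^{O(J)}\mathcal H^{-n}/M$, and the sum of $1/\operatorname{rad}(M)$ over these tuples is at most $(\mathcal H+n)^n$. By \eqref{eq:mean}, their contribution is at most
$$
N(N\Gamma^6)^{-1/2}L^{O(J)}(1+n/\mathcal H)^n\le\sqrt N\,\Gamma^{-1}.
$$
Therefore $|S_0|\ge\Gamma^{-1}$.

\emph{The transfer.} Let $j<J$, $D:=D_{j+1}$ and $m:=Qy$. By \eqref{eq:twist}, we have $S_j=\E_{D,P,\mathbf u}\sum_{x\bmod Pu}g_{Pu}(x/D)\Theta(x)$, where
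$$
\Theta(x):=\E_{Q,\mathbf y}\sum_{h\equiv xm\bmod Pu}g_m\Bigl(\frac h{DPu}\Bigr)\tilde w_j(h;P,Q,\mathbf v).
$$
Apply Cauchy--Schwarz and extend $P$ to all integers. This gives
$$
|S_j|^2\le4L^4\sum_P\psi(P/G)\,\E_{D,\mathbf u}\one_{u\text{ squarefree}}\,u\sum_{x\bmod Pu}|\Theta(x)|^2.
$$
On expanding, we get pairs $(h,m),(h',m')$ with $hm'-h'm=sPu$ for an integer $s$.

Let $s\ne0$. A prime factor of $m$ divides $Pu$ exactly when it divides $m'$, and symmetrically. If $(m,m')=1$, then $h/(Pu)\equiv s/m'\bmod m$ and $h'/(Pu)\equiv-s/m\bmod m'$. So, in all cases,
$$
g_m\Bigl(\frac h{DPu}\Bigr)\overline{g_{m'}\Bigl(\frac{h'}{DPu}\Bigr)}=g_{mm'}(s/D).
$$
By \eqref{eq:rec}, these terms add up to $S_{j+1}$.

If $s=0$, then $m=m'$ and $h=h'$. Conditionally on $m$, we may replace $w_j$ by $W_j$ in the average over $Q,\mathbf y$. Also,
$$
\Pr(Qy=m)\le(rn)!\,\mathcal H^{-rn}L^{O(Jr)}/m\le\Gamma^{2r}r^{rn}/m.
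$$
By Cauchy--Schwarz and \eqref{eq:size}, these terms contribute at most $2\Gamma^{-22r}r^{rn}\mathcal E_j\le2\Gamma^{-5r}$. Thus $|S_j|^2\le4L^4(|S_{j+1}|+2\Gamma^{-5r})$, and induction gives $|S_j|\ge\Gamma^{1-2r}$ for all $j\le J$.

\emph{The contradiction.} Take $j=J$. We may replace $w_J$ by $W_J$ in $S_J$, and we have $\E_Q|g_P(s/(D_JQv))|^2\ll L^4$. Cauchy--Schwarz, \eqref{eq:size} and \eqref{eq:energy} give
$$
\Gamma^{2-4r}\le|S_J|^2\ll L^8\,\Gamma^{35r}\mathcal E_J\le L^8\,\Gamma^{52r}r^{-rn}.
$$
This implies $2^J\le J^{56}$, which is false for large $J$.
\end{proof}

\subsection{Proof of \eqref{eq:energy}}\label{sec:energy}

Fix $D_j$ and the entries of $\mathbf v$ other than the bulk primes. All estimates will be uniform in them. We may assume that $D_j$ is squarefree, since otherwise $w_j=0$.

Unfolding \eqref{eq:rec} produces a complete binary tree, with root at level $j$ and with the rows of $\mathbf v$ as leaves at level $0$. We sum over a frequency $s_\nu$ at each node $\nu$, in $L^{O_J(1)}$ ways. We also average over a list $\mathbf u_\nu$ at each internal node, keeping only squarefree $u_\nu$. Each node carries a \emph{pair}, and the pair of the root is $(P,Q)$. Suppose that $\nu$ has level $t\ge1$ and pair $(Q_1,Q_2)$, and that its children $\nu',\nu''$ have frequencies $h,h'$. Then their pairs are $(P_\nu,Q_1)$ and $(P_\nu,Q_2)$, where
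\begin{equation}\label{eq:pivot}
P_\nu=\frac{hy'Q_2-h'yQ_1}{s_\nu u_\nu}.
\end{equation}
Here $y,y'$ are the products of the bulk primes below $\nu',\nu''$, multiplied by primes from blocks of index greater than $t$. So all pairs are linear functions of $(P,Q)$. Each term of $w_j$ is a product of the following factors.
\begin{enumerate}
\item[(a)] An archimedean factor, made of the cutoffs $\psi$ and the functions $\sqrt{N/M}\,\widehat\phi$ at the leaves. By \eqref{eq:size}, it is Lipschitz in $P/G$, $Q/G$ and the logarithms of the bulk primes, with constant $L^{O_J(1)}$.
\item[(b)] The number $\prod_\nu u_\nu$, times the indicator that all $P_\nu$ are integers and that each $s_\nu$ is coprime to both members of the pair at $\nu$.
\item[(c)] For each prime $\ell\mid D_j$, say $\ell\in\mathcal L_t$, the product $\mathcal T_\ell:=\prod_\nu g_\ell(\pm\zeta_\nu)$ over the nodes of level $t-1$. Siblings have opposite signs.
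\end{enumerate}
In (c), for a node of level $i\ge t-1$ we put $\zeta_\nu:=s_\nu/(D_iM_\nu/\ell)$, where $M_\nu$ is the product of its pair and its list. By \eqref{eq:pivot}, at nodes of level at least $t$,
\begin{equation}\label{eq:zeta}
\zeta_{\nu'}-\zeta_{\nu''}=\zeta_\nu,\qquad\frac{\zeta_{\nu'}}{\zeta_{\nu''}}=\frac{hy'Q_2}{h'yQ_1}.
\end{equation}

\emph{Step 1: removing $g_{Qzy}$.} The factors (b) and (c) are bounded by $N^{o(1)}$. They have a period $N^{o(1)}$ in $P$ which is independent of $Q$ and coprime to $Qzy$. Put $\beta_m(x):=|g_m(s/(D_jvx))|^2$, and let $R\le N^{o(1)}$ be a positive integer. We claim that
\begin{equation}\label{eq:crt}
\E_Q\max_{\mathcal R}\Bigl|\sum_{P\in\mathcal R}\bigl(\beta_Q(P)-\E\beta_Q\bigr)\Bigr|\le GN^{-\eta+o(1)},
\end{equation}
where $\mathcal R$ runs over the progressions of difference $R$ in $[1,5G]$.

By completion, the maximum is $\ll G\sum_{0<|i|\le Q/2}|\widehat\beta_Q(i/R)|/|i|$. For $Q=q_1q_2$, \eqref{eq:twist} gives
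$$
\widehat\beta_Q(x)=\widehat\beta_{q_1}(x/q_2^2)\,\widehat\beta_{q_2}(x/q_1^2),
$$
and both factors have modulus at most $1$. At least one of $q_1,q_2$ does not divide $i$. If $q_1\nmid i$, then Parseval's identity gives
$$
\E_{q_2}\bigl|\widehat\beta_{q_1}(i/(Rq_2^2))\bigr|^2\ll L^2Z^{-1}\|g_{q_1}\|_4^4\ll L^2N^{-2\eta},
$$
because the Fourier coefficients of $\tilde f_{q_1}$ are at most $N^{-\eta}$. The other case is symmetric, and \eqref{eq:crt} follows.

By \eqref{eq:crt} and partial summation, we can replace $|g_Q|^2$ by its mean in each term of $\mathcal E_j$. The Chinese remainder theorem then does the same for $|g_{zy}|^2$. The total error is $O(N^{-\eta/2})$, and both means are at most $1$.

We reassemble $|W_j|^2$ and use positivity to extend $Q$ to all integers. Likewise, we let the bulk primes range over all primes of $I$, with probability proportional to $1/p$. This costs a factor $L^4e^{O(rn)}$. It remains to bound the average, over permutations $\sigma$ of the bulk positions, of
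$$
C(\sigma):=\sum_s\E\,\frac1{G^2}\sum_{P,Q}\psi(P/G)\psi(Q/G)\,w_j\,\overline{w_j^\sigma}.
$$

\emph{Step 2: separating the moduli.} Fix the frequencies and the lists $\mathbf u_\nu$ in both trees. Let $R=L^{O_J(1)}$ be the absolute value of the product of all frequencies. Up to $O(N^{-1/3})$, the normalized sum over $P,Q$ equals
$$
\mathcal A\cdot\mathcal F\cdot\mathcal V\cdot\prod_{\ell\mid D_j}\E_{P,Q\bmod\ell}\,\mathcal T_\ell\overline{\mathcal T_\ell^\sigma}.
$$
Here $\mathcal A=O(1)$ is the archimedean integral. The factor $\mathcal F$ is the density of the conditions (b) at the primes dividing $R$, and it depends on the bulk primes only modulo $R$. Finally, $\mathcal V$ is $\prod u_\nu$ times the density of (b) at the primes dividing the $u_\nu$.

Suppose that $p\in\mathcal U_t$ divides $u_\nu$ at $e_p\ge1$ nodes of the two trees. These nodes have level $t$, and their pairs are invertible linear functions of $(P,Q)$ modulo $p$. So $p$ imposes $e_p$ nontrivial homogeneous linear congruences. It contributes $p^{e_p-1}$ to $\mathcal V$ if all their $2\times2$ determinants vanish, and $p^{e_p-2}$ otherwise.

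Each determinant is a polynomial over $\mathbb F_p$ of degree $O_J(n)$ in the bulk primes, which are smaller than $p$. By the Schwartz--Zippel lemma, it is either the zero polynomial or vanishes with probability $O_J(n\exp(-L^{0.8}))$. Outside an event with probability of this order, $\mathcal V$ therefore equals a number $\mathcal V_0$ independent of the bulk primes. Both $\mathcal V$ and $\mathcal V_0$ are at most $\prod_pp^{e_p-1}$.

The mean of $\prod_pp^{e_p-1}$ over the lists $\mathbf u_\nu$ is at most $L^{O(Jr)}$. Indeed, there are $2jr$ entries, and a prescribed repetition in $\mathcal U_t$ has probability at most $L^2/U_t$ and weight at most $2U_t$. The remaining factors are at most $Y^{O_J(1)}$, so we may replace $\mathcal V$ by $\mathcal V_0$.

Now divide $I$ into intervals as in Lemma \ref{lem:pnt}, which applies to the modulus $RD_j$. On a product of such intervals, $\mathcal A$ varies by $O(\exp(-L^{0.09}))$. We may thus treat the residues of the bulk primes as independent uniform units, independent of their sizes. Step 3 shows that $\E|\mathcal T_\ell\mathcal T_\ell^\sigma|\ll_J1$ in this model, so all errors together are at most $\varepsilon$. We obtain
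\begin{equation}\label{eq:C}
|C(\sigma)|\le\varepsilon+L^{O(Jr)}\sum_{\text{frequencies}}\ \max_{(\mathbf u_\nu)}\ \E\mathcal F\prod_{\ell\mid D_j}\bigl|\E\,\mathcal T_\ell\overline{\mathcal T_\ell^\sigma}\bigr|.
\end{equation}

\emph{Step 3: cancellation.} Work modulo a prime $\ell\in\mathcal L_t$ dividing $D_j$, with $P,Q$ uniform and the bulk primes uniform units. Let $\mathcal C$ be a set of nodes of level at least $t-1$ which meets each path from the root to a leaf exactly once. Consider the event that the pairs on $\mathcal C$ consist of units. The same then holds at all their ancestors.

We claim that, on this event, $(\zeta_\nu)_{\nu\in\mathcal C}$ takes each value with probability $O_J(\ell^{-|\mathcal C|})$. By \eqref{eq:zeta}, this vector determines $\zeta$ at all ancestors. The value at the root has probability $O(1/\ell)$. Reveal the products of the bulk primes from the root downwards. Given the product below a node, the product below its first child is a uniform unit, and the ratio in \eqref{eq:zeta} prescribes its square. Each of the $|\mathcal C|-1$ splittings thus costs at most $2/(\ell-1)$, as required. In particular, $\|\mathcal T_\ell\|,\|\mathcal T_\ell^\sigma\|\ll_J1$.

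Suppose that $\sigma$ does not preserve the unordered partition of the bulk positions into rows. Then two positions lie in the same leaf of the second tree and in different leaves of the first. Let $\nu$ be their lowest common ancestor in the first tree, let $t$ be its level, and take $\ell\in\mathcal L_t$ dividing $D_j$. Multiply the two residues by $\lambda$ and $\lambda^{-1}$, where $\lambda\in\mathbb F_\ell^\times$.

This preserves the measure, $\mathcal T_\ell^\sigma$, and $\zeta:=\zeta_\nu$. In $\mathcal T_\ell$, it changes only the factors at the two children of $\nu$, and it multiplies the ratio in \eqref{eq:zeta} by $\lambda^{\pm2}$. Up to conjugation, the average of their product over $\lambda$ is
$$
\frac1{\ell-1}\sum_xg_\ell(x)\overline{g_\ell(x-\zeta)}\bigl(1\pm\chi_\ell(x)\chi_\ell(x-\zeta)\bigr).
$$
The Fourier coefficients of $g_\ell$ and $g_\ell\chi_\ell$ have moduli $|\tilde f_\ell(x)|/\sqrt\ell$ and $|\langle\tilde f_\ell,\chi_\ell(\cdot-x)\rangle|$, for $x\bmod\ell$. By \eqref{eq:unif}, these are at most $2\varepsilon$. So the two autocorrelations above have norm at most $2\varepsilon$ as functions of $\zeta$. Apply the claim to $\nu$ together with the nodes of level $t-1$ not below it. This gives $\|\E_\lambda\mathcal T_\ell\|\ll_J\varepsilon$, and hence $|\E\,\mathcal T_\ell\overline{\mathcal T_\ell^\sigma}|\ll_J\varepsilon$. By \eqref{eq:C}, $|C(\sigma)|\le\varepsilon L^{O_J(1)}$.

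\emph{Step 4: the remaining permutations.} These form a proportion $r!\,n!^r/(rn)!\le e^{O(rn)}r^{-rn}$. For them we use $|C(\sigma)|\le C(\mathrm{id})$.

To bound $\E\mathcal F$ for $\sigma=\mathrm{id}$, reveal the bulk products modulo $R$ from the root downwards. At an internal node, let $d$ be the product below the first child. Let $s_1,s_2$ be the frequencies of this node in the two trees, and let $h_1',h_2'$ be those of its second child. By \eqref{eq:pivot} and the coprimality in (b), the conditions at this node prescribe $d^2$ modulo $a_i:=|s_i|/(s_i,h_i')$, for $i=1,2$. This has conditional probability at most $L^{o(1)}/[a_1,a_2]$. For fixed $h_1',h_2'$, the divisor bound gives
$$
\sum_{s_1,s_2}\frac1{[a_1,a_2]}\le L^{o(1)}\sum_{a_1,a_2\le\Gamma^{35r}}\frac1{[a_1,a_2]}=L^{o(1)}.
$$
We sum over the internal frequencies, starting at the root. Each of the $2r$ leaf frequencies has at most $2\Gamma^8$ values. So \eqref{eq:C} gives $C(\mathrm{id})\le\Gamma^{16r}L^{O(Jr)}$. Altogether,
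$$
\mathcal E_j\le\Gamma^{16r}L^{O(Jr)}e^{O(rn)}r^{-rn}+\varepsilon L^{O_J(1)}.
$$
Since $r^{rn}=L^{O_J(1)}$, this proves \eqref{eq:energy}.\qed

\subsection{A common centre}\label{sec:centre}

The notation introduced in the proof of Proposition \ref{prop:quad} is no longer in force. The \emph{kernel} of a nonzero integer $x$ is the squarefree integer $\beta$, of either sign, such that $x/\beta$ is a square.

\begin{lem}\label{lem:kernel}
Let $\mathcal P$ be a set of at least $\rho Z$ odd primes in $(Z,2Z]$, with signs $\alpha_p=\pm1$, and let $\delta>0$. Put $i:=\lceil10L/\log Z\rceil$ and $\Xi:=2i/(\rho\delta^2)$. If $\Xi\le\sqrt Z$, then at most $2\Xi^i$ squarefree integers $|\beta|\le N^2$ satisfy $\E_{p\in\mathcal P}\alpha_p\chi_p(\beta)\ge\delta$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of these integers. Take $i$th powers, sum over $\mathcal S$, and apply Cauchy--Schwarz. For distinct $\beta,\beta'\in\mathcal S$, the map $q\mapsto\chi_q(\beta\beta')$ on odd $q$ is a nonprincipal character of modulus at most $4N^4$. Therefore
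$$
\delta^{2i}|\mathcal S|^2\le\frac{i!}{(\rho Z)^i}\sum_{\substack{q\le(2Z)^i\\q\text{ odd}}}\Bigl|\sum_{\beta\in\mathcal S}\chi_q(\beta)\Bigr|^2\le\frac{i!}{(\rho Z)^i}\bigl((2Z)^i|\mathcal S|+4N^4|\mathcal S|^2\bigr).
$$
Since $(\Xi/Z)^i\le N^{-5}$, the last term can be absorbed.
\end{proof}

\begin{prop}\label{prop:centre}
There are coprime integers $1\le\lambda_1\le N^{o(1)}$ and $|\lambda_0|\le N^{1+o(1)}$ such that $\Lambda(a):=\lambda_1a-\lambda_0$ has the same kernel for $N^{1/2-o(1)}$ elements $a\in A$.
\end{prop}

\begin{proof}
\emph{An amplified moment.} Put $w:=\lfloor L^{2/3}/(\log L)^2\rfloor$. By \eqref{eq:T}, we can find $w$ good primes $p\in[L^2,L^{O(K)}]$ with $\Pr_{a\in A}(a\in T_p)\ll L^{-3}$. Their product $D$ satisfies $e^w\le D=Y^{o(1)}$. For these primes $\sigma_p:=1-\tau_p\in[1/6,19/20]$, since $\|\mu_p\|^2\le5$. Put
$$
W:=\prod_{p\mid D}(1-\one_{T_p}),\qquad\sigma:=\prod_{p\mid D}\sigma_p.
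$$
Then $W=1$ on all but $o(|A|)$ elements of $A$.

Let $\delta:=\varepsilon^2$. By Proposition \ref{prop:quad}, there are a set $A'\subseteq A$ of size $\gg_K|A|$ on which $W=1$, a set $\mathcal L$ of at least $\delta Y$ primes in $(Y,2Y]$, signs $\alpha_\ell$ and residues $t_\ell$, such that
\begin{equation}\label{eq:bias}
\E_{a\in A'}\alpha_\ell\chi_\ell(a-t_\ell)\ge\delta\quad\text{for all }\ell\in\mathcal L.
\end{equation}
Note that $(L/\delta)^k=e^{o(w)}$. As $k$ is even, Jensen's inequality gives
$$
\sum_x\phi(x/N)W(x)\bigl(\E_{\ell\in\mathcal L}\alpha_\ell\chi_\ell(x-t_\ell)\bigr)^k\ge\sqrt Ne^{-o(w)}.
$$

Expand the power. The tuples in which exactly $k-2u$ primes have odd multiplicity form a proportion at most $(k^2/|\mathcal L|)^u$. For $0<u<k/2$, each gives a sum of modulus at most $Y^{k/2-u+o(1)}$. This follows from the P\'olya--Vinogradov inequality, after splitting into classes modulo $D$ and removing the coprimality conditions by inclusion--exclusion. For $u=k/2$, we use the bound $O(N)$. Since $Y^k=NY^{1+o(1)}$, the tuples with $u>0$ contribute at most $\sqrt NY^{-1/2+o(1)}$. Hence
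$$
\E_q\Bigl|\sum_x\phi(x/N)W(x)\chi_q(x-t_q)\Bigr|\ge\sqrt Ne^{-o(w)}.
$$
Here $q$ is the product of $k$ distinct random primes of $\mathcal L$. The integer $t_q\in[0,qD)$ is divisible by $D$ and congruent to $t_\ell$ modulo each $\ell\mid q$.

Let $\gamma_d$, for $d\mid D$, be the transforms associated with $\xi_p:=(1-\one_{T_p})/\sigma_p-1$. We have $W=\sigma\prod_{p\mid D}(1+\xi_p)$ and $|\xi_p|\le5$. Put $H:=q/N$ and $\theta:=t_q/q$. Apply \eqref{eq:poisson} modulo $qd$, and write each frequency as $sv^2$ with $s$ squarefree. Then $v<Y$, so $(v,q)=1$. We obtain
\begin{equation}\label{eq:dual}
\E_q\Bigl|\sum_{s\text{ squarefree}}\chi_q(s)b_s\Bigr|\ge\sigma^{-1}e^{-o(w)},
\end{equation}
where, for $s\ne0$,
$$
b_s:=\sum_{v\ge1}b_{s,v},\qquad b_{s,v}:=\sum_{d\mid D}\frac{\chi_q(d)}{\sqrt{Hd}}\,\gamma_d\Bigl(\frac{sv^2}q\Bigr)e\Bigl(-\frac{\theta sv^2}d\Bigr)\widehat\phi\Bigl(\frac{sv^2}{Hd}\Bigr).
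$$
The array $(b_s)$ depends only on the parameters $q\bmod4D$, $\theta\in[0,D]$ and $H\in[Y,Y^{3/2}]$. It is supported on $|s|\le Y^2$, and satisfies $\sum_s|b_s|\le Y$ and $|b_s|\le D^{O(1)}$.

\emph{Large $s$.} Fix the parameters. For $S\ge D^4$ and $l\le\sqrt{2S}$, we claim that
\begin{equation}\label{eq:bsv}
\sum_{S<|s|\le2S,\ l\mid s}|b_{s,v}|^2\ll\frac1{\sigma lv^2}.
\end{equation}
On this range, $(Hd)^{-1/2}\widehat\phi(sv^2/Hd)$ has supremum and variation $O(1/(v\sqrt S))$. Write $s=ls'$. As a function of $s'\bmod D$, the product $\gamma_d\overline{\gamma_{d'}}$ has Fourier coefficients of modulus at most
$$
B(d,d'):=\prod_{p\mid(d,d')}\|\xi_p\|^2\prod_{p\mid dd'/(d,d')^2}\frac5{\sqrt p}.
$$
Its sum against any linear phase, over an interval of length at most $S/l$, is therefore $\ll B(d,d')(S/l+D\log D)\ll B(d,d')S/l$. Finally, $\sum_{d,d'}B(d,d')=\prod_{p\mid D}(1/\sigma_p+10/\sqrt p)\ll1/\sigma$. This proves \eqref{eq:bsv}.

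Put $i:=\lceil(\log L)^3\rceil$, and let $\omega$ count prime factors. Every squarefree $s$ has a divisor $l\le\sqrt{|s|}$ with $\omega(s)\le2\omega(l)+1$. By \eqref{eq:bsv} and Minkowski's inequality in $v$,
$$
V:=\sum_{\substack{|s|>D^4\\s\text{ squarefree}}}(2i)^{\omega(s)+1}|b_s|^2\le\frac{L^{O(1)}}\sigma\prod_{p\le Y}\Bigl(1+\frac{4i^2}p\Bigr)=\sigma^{-1}e^{o(w)}.
$$
Bonami's inequality \cite{Bo} states that $\|\sum_Ta_T\prod_{j\in T}\epsilon_j\|_{2i}^2\le\sum_T(2i-1)^{|T|}a_T^2$ for real $a_T$ and independent uniform signs $\epsilon_j$. It shows that the sum of $|b_{s_1}\cdots b_{s_{2i}}|$, over squarefree $|s_j|>D^4$ with square product, is at most $V^i$.

Let $\Sigma$ be the part of the sum in \eqref{eq:dual} with $|s|>D^4$, for our fixed array. Each value of $q$ has probability at most $e^{o(w)}(2Y)^{-k}$. Extend $q$ to all odd integers up to $(2Y)^k$, where nonsquare products give character sums $Y^{O(i)}$. We get
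$$
\E_q|\Sigma|^{2i}\le e^{o(w)}\bigl(V^i+Y^{O(i)-k}\bigr).
$$
So $|\Sigma|>\sigma^{-3/4}$ with probability at most $e^{-wi/50}$, which is smaller than any fixed power of $1/Y$. A net of $Y^{O(1)}$ parameter values approximates every array within $1$ in $\ell^1$. Hence, with probability at least $1-Y^{-10}$, we have $|\Sigma|\le2\sigma^{-3/4}$ for the array belonging to $q$ itself.

\emph{Small $s$.} By \eqref{eq:dual}, the part with $|s|\le D^4$ now has mean modulus at least $1$. It is always at most $D^{O(1)}$, so its modulus exceeds $1/2$ with probability at least $D^{-O(1)}$. For such $q$, there are $0<|s|\le D^4$, $d\mid D$ and $v_0$ with
$$
\Bigl|\sum_{v\ge1,\ v\equiv v_0\bmod d}e(\theta sv^2/d)\,\widehat\phi(sv^2/Hd)\Bigr|\ge\sqrt H\,D^{-O(1)}.
$$
We use the inverse form of Weyl's inequality \cite[Section 1.1]{Ta}: if a sum of $e(\alpha x^2+\alpha'x)$ over at most $U$ consecutive integers has modulus at least $\rho U$, then $\alpha$ has a multiple $m\alpha$ within $O(\rho^{-O(1)}U^{-2})$ of an integer, with $1\le m\ll\rho^{-O(1)}$. After partial summation, it applies with $\alpha=\theta sd$ and $U\asymp\sqrt{HD}$. Thus
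$$
\lambda_1t_q\equiv\lambda_0\bmod q\quad\text{for some }1\le\lambda_1\le D^{O(1)},\ |\lambda_0|\le ND^{O(1)}.
$$

This holds for at least $Y^{-o(1)}|\mathcal L|^k$ tuples. The first $k-1$ primes of a tuple have product at least $N$, so they are compatible with at most $Y^{o(1)}$ pairs $(\lambda_1,\lambda_0)$. Hence one pair satisfies $\lambda_1t_\ell\equiv\lambda_0\bmod\ell$ on a set $\mathcal L'\subseteq\mathcal L$ of size $Y^{1-o(1)}$. As $\lambda_1<Y$, we may divide out the common factor of $\lambda_1$ and $\lambda_0$.

By \eqref{eq:bias}, at least $\delta|A'|/2$ elements $a$ satisfy $\E_{\ell\in\mathcal L'}\alpha_\ell\chi_\ell(\lambda_1)\chi_\ell(\Lambda(a))\ge\delta/2$. For these $\Lambda(a)\ne0$, and its kernel satisfies the same inequality with $\delta/3$. Lemma \ref{lem:kernel} leaves $N^{o(1)}$ possible kernels, and we choose the most popular one.
\end{proof}

\subsection{Conclusion}

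Fix a good scale $Z=N^{1/10+o(1)}$, and let $\Lambda$ be as in Proposition \ref{prop:centre}.

\begin{lem}\label{lem:swap}
Let $(V_1,V_2)$ be $(A,-B)$ or $(-B,A)$. Suppose that $\Lambda$ has kernel $\beta$ at $N^{1/2-o(1)}$ points of $V_1$. Then $\Lambda$ has a kernel $\beta'$ at $N^{1/2-o(1)}$ points of $V_2$, where $|\beta'|\le L^{O(K)}$ and $\chi_p(\beta\beta')=-1$ for at least $2/3$ of the primes in $(Z,2Z]$.
\end{lem}

\begin{proof}
By symmetry, take $V_1=A$. Let $V$ be the set of $v\ge1$ with $\beta v^2\in\Lambda(A)$. Let $\mathcal P$ be the set of good primes in $(Z,2Z]$ not dividing $\lambda_1\beta$. Since $V\subseteq[1,N^{1/2+o(1)}]$ has $N^{1/2-o(1)}$ elements, the large sieve gives $\E_{p\in\mathcal P}\|\mu_{V,p}-1\|^2=o(1)$.

The function $v\mapsto\nu_p(\Lambda^{-1}(\beta v^2))$ on $\mathbb F_p$ has norm at most $\sqrt{10}$ and mean $1+\E_{x\in V_2}\chi_p(\beta\Lambda(x))$. By \eqref{eq:orth}, its average over $v\in V$ and $p\in\mathcal P$ is $o(1)$. Consequently,
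$$
\E_{x\in V_2}\E_{p\in\mathcal P}\chi_p(\beta\Lambda(x))=-1+o(1).
$$
For at least half of the points $x\in V_2$, the kernel $\beta'$ of $\Lambda(x)$ therefore satisfies $\E_{p\in\mathcal P}\chi_p(\beta\beta')\le-4/5$. This gives the last assertion. By Lemma \ref{lem:kernel}, there are $L^{O(1)}$ such kernels, so one of them occurs at $\sqrt N/L^{O(K)}$ points or more.

If $\Lambda(x)=\beta'v^2$ with $x\in V_2$ and $v\ge1$, then $v$ lies in an interval of length $\sqrt{\lambda_1N/|\beta'|}$. Since $(\lambda_0,\lambda_1)=1$, it also lies in one of at most $2^{\omega(\lambda_1)+1}\ll\sqrt{\lambda_1}$ classes modulo $\lambda_1$. There are thus $\ll\sqrt{N/|\beta'|}+N^{o(1)}$ such points, and so $|\beta'|\le L^{O(K)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Starting from Proposition \ref{prop:centre}, apply Lemma \ref{lem:swap} from $A$ to $-B$, and then from $-B$ to $A$. We obtain nonzero integers $\beta',\beta''$ of size at most $L^{O(K)}$ such that $\chi_p(\beta'\beta'')=-1$ for at least $2/3$ of the primes in $(Z,2Z]$. By the Siegel--Walfisz theorem, this proportion is at most $1/2+o(1)$. This contradiction proves the theorem.
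\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970), 335--402.

\bibitem{El} C. Elsholtz, \emph{The inverse Goldbach problem}, Mathematika \textbf{48} (2001), 151--158.

\bibitem{EH} C. Elsholtz and A. J. Harper, \emph{Additive decompositions of sets with restricted prime factors}, Trans. Amer. Math. Soc. \textbf{367} (2015), 7403--7427.

\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{GH} B. Green and A. J. Harper, \emph{Inverse questions for the large sieve}, Geom. Funct. Anal. \textbf{24} (2014), 1167--1203.

\bibitem{HY} B. Hu and C. H. Yip, \emph{Additive and multiplicative irreducibility of arithmetic sets under small perturbations}, arXiv:2612.34858.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

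\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Equidistribution from the Chinese remainder theorem}, Adv. Math. \textbf{385} (2021), 107776.

\bibitem{Le} P. Leonetti, \emph{On the inverse Goldbach problem}, arXiv:2610.15758.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The exceptional set in Goldbach's problem}, Acta Arith. \textbf{27} (1975), 353--370.

\bibitem{OA} OpenAI, \emph{The additive indecomposability of the primes}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{Sh} X. Shao, \emph{On an inverse ternary Goldbach problem}, Amer. J. Math. \textbf{138} (2016), 1167--1191.

\bibitem{SSV} B. Sudakov, E. Szemer\'edi, and V. H. Vu, \emph{On a question of Erd\H{o}s and Moser}, Duke Math. J. \textbf{129} (2005), 129--155.

\bibitem{Ta} T. Tao, \emph{Higher order Fourier analysis}, Graduate Studies in Mathematics, vol. 142, American Mathematical Society, 2012.

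\end{thebibliography}

\end{document}
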